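\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\bomg}{\boldsymbol{\omega}}
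\newcommand{\eps}{\epsilon}

\title[Jumps along a single special divisor]{Picard rank jumps along a single special divisor for K3 surfaces with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shankar, Shankar, Tang and Tayou proved that an integral point of a GSpin Shimura variety meets the union of the special divisors in a square class at infinitely many primes. We give a lower bound for the number of such primes which applies to arbitrary sets of special divisors, and which gains a power when the point has real multiplication by a field of degree $d\geq 2$. For these points only finitely many special divisors are $S$-integral. If the rank $n$ over the field is at least $4$, the point meets each large divisor $\cZ(m)$ at $m^{d-1-\eps}-[K:\Q]$ primes or more, uniformly along the Shimura subvariety containing it. A K3 surface of this kind has at least $(\log x)^{2/(n-2)-\eps}$ primes of norm at most $x$ where its Picard rank jumps.
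\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Picard rank jumps for K3 surfaces with real multiplication}
Consider a K3 surface $X$ over a number field $K$. At a prime $\fP$ of good reduction, $\Pic(X_{\overline K})$ is a sublattice of $\Pic(X_{\overline\fP})$, and the Picard rank is said to jump if the second lattice has larger rank. Shankar, Shankar, Tang and Tayou \cite{SSTT} showed that this happens for infinitely many $\fP$, under a good reduction hypothesis which Tayou \cite{Tay} later removed.

Fix a complex embedding of $K$ and let $T(X)$ be the transcendental lattice. By Zarhin \cite{Zar}, the self-adjoint Hodge endomorphisms of $T(X)_\Q$ form a totally real field $E$. Put $d=[E:\Q]$ and $n=\dim_E T(X)_\Q$. When $E\neq\Q$, we can prescribe the square of the new class.

\begin{theorem}\label{k3}
Assume that $d\geq2$ and $n\geq 4$. There is an integer $c\geq1$, depending only on $T(X)$, such that the following hold for every $\eps>0$.
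\begin{enumerate}
\item For every large enough integer $m$, there are at least $m^{d-1-\eps}$ primes $\fP$ such that $X_{\overline\fP}$ has a line bundle of self-intersection $-2c^2m$ orthogonal to $\Pic(X_{\overline K})$.
\item For every large enough $x$, the Picard rank jumps at $(\log x)^{\frac{2}{n-2}-\eps}$ or more primes of norm at most $x$.
\end{enumerate}
\end{theorem}

The condition $d\geq2$ holds, for example, if an automorphism multiplies the $2$-form by a root of unity of order other than $1,2,3,4,6$. Part (2) is of interest for even $n$, where the jumps have density zero after a finite extension of $K$ by Charles \cite{Ch1}.

\subsection{GSpin Shimura varieties}
Let $(L,Q)$ be a maximal even lattice of signature $(b,2)$ with $b\geq3$. We write $\cM$ for the integral model of its GSpin Shimura variety $M$, and $\cZ(m)$ for the special divisors. As in \cite{SSTT}, a point of $M$ is called \emph{Hodge-generic} if it lies on no special divisor. The main theorem of that paper \cite[Theorems 1.8 and 2.4]{SSTT} says that a Hodge-generic $\cY\in\cM(\cO_K)$ meets $\bigcup_k\cZ(Dk^2)$ at infinitely many primes.

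We say that $\cY$ has \emph{real multiplication} by a totally real field $E$ if $E$ acts on its Hodge structure $L_\Q$ by self-adjoint endomorphisms. The field $E=\Q$ is always allowed. The point then lies on a Shimura subvariety $M_E$ attached to a quadratic space over $E$, see \S\ref{sec_RM}. If $E\neq\Q$, then $M_E$ is compact and its points have potentially good reduction everywhere. The examples of integral points given in \cite[\S1.4]{SSTT} are of this kind. Our main result is the following.

\begin{theorem}\label{main}
Let $\cY\in\cM(\cO_K)$ be Hodge-generic, with real multiplication by a field $E$ of degree $d\geq1$, and let $\eps>0$. There is $N_0$ with the following property. If $N\geq N_0$ and $\cD$ is a set of integers in $[N,2N]$ with $1\leq|\cD|\leq N^{1/2}$, then the number of primes of $K$ at which $\cY$ meets $\bigcup_{m\in\cD}\cZ(m)$ is at least
\[
N^{-\eps}\min\bigl(|\cD|\,N^{d-1},\,N^{\frac{b-2}{4}}\bigr)-[K:\Q].
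\]
If $d\geq2$, then $N_0$ depends only on $\eps$ and $M_E\to M$, and not on $K$ or $\cY$.
\end{theorem}

Taking for $\cD$ the integers $Dk^2$ in $[N,2N]$ recovers the theorem of \cite{SSTT}. When $d\geq 2$, the set $\cD$ can be a single integer.

\begin{corollary}\label{single}
Assume that $d\geq2$, and put $\theta=\min(d-1,\frac{b-2}{4})>0$.
\begin{enumerate}
\item For $m\geq N_0$, the point $\cY$ meets $\cZ(m)$ at $m^{\theta-\eps}-[K:\Q]$ or more primes.
\item For every finite set $S$ of primes, as $m\to\infty$,
\[
\sum_{\fP\notin S}(\cY.\cZ(m))_\fP\log\Nm\fP\sim\tfrac12[K:\Q]\,a(m)\log m,
\]
where $a(m)\asymp m^{b/2}$ is the Eisenstein coefficient \eqref{eis}.
\end{enumerate}
In particular, $\cY$ is $S$-integral with respect to only finitely many of the $\cZ(m)$.
\end{corollary}

Put $n=(b+2)/d$. Then $\theta=d-1$ for $n\geq4$. We expect this exponent to be optimal: $\cZ(m)$ breaks into about $m^{d-1}$ pieces on $M_E$, and each piece should behave like a random integer with $m^{o(1)}$ prime factors.

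\begin{theorem}\label{count}
Assume that $d\geq2$ and $n\geq4$, and let $\eps>0$. For large $x$, the point $\cY$ meets $\bigcup_m\cZ(m)$ at $(\log x)^{\frac{2}{n-2}-\eps}$ or more primes of norm at most $x$.
\end{theorem}

The method of \cite{SSTT} goes back to Charles \cite{Ch2} and Shankar--Tang \cite{ST}, and was extended in \cite{Tay,MT}. A quantitative version for pairs of elliptic curves is the subject of \cite{LB}. The local estimates of \cite{SSTT,Tay,MT} hold on average over $m$ and say nothing about a given divisor. Finiteness of $S$-integral special divisors is an analogue of the theorem of Baker--Ih--Rumely \cite{BIR} on torsion points and of Habegger's theorem \cite{Hab} on singular moduli. Over global function fields it was recently proved for ordinary points by Jiang--Shankar \cite{JS}, through an algebraicity statement which they expect to fail over number fields.

We expect finiteness to hold for $d=1$ as well, but we do not prove it. In that case our estimates allow a single special endomorphism at a single place to account for the whole intersection with $\cZ(m)$, and Theorem \ref{main} needs $|\cD|>N^\eps$.

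\subsection{Strategy of the proof}
Like \cite{SSTT}, we compare a global intersection number with its local terms. The argument is a form of Runge's method \cite{Bom,LF}: one place can account for only a few components of a very reducible divisor.
\begin{enumerate}
\item The total intersection of $\cY$ with $\cZ(m)$ has size $m^{b/2}\log m$. We take this from \cite{HM} and \cite{SSTT}, and make it uniform on $M_E$.
\item The diophantine bound of \cite[Theorem 5.8]{SSTT} limits the contribution of one special endomorphism of norm $m$ to $m^{b/2+\eps}$. The main new step lowers this to $m^{b/2-\theta+\eps}$. Borcherds products are not available on $M_E$, so we transfer the question to a CM point of $M_E$. There we count in the manner of Gross--Zagier \cite{GZ} and Bruinier--Kudla--Yang \cite{BKY}.
\item A congruence in de Rham cohomology bounds from below the determinant of any $n-1$ or $n$ special endomorphisms which are independent over $E$. Together with (2), this controls all places at once, except those of superspecial reduction.
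\item Superspecial primes can carry a positive proportion of the total. We evaluate their contribution by the circle method. We then show that the proportion is less than $1$ by applying (1) at a smaller scale.
\end{enumerate}

\subsection{Organization of the paper}
In \S\ref{gspin} we define the action of $E$ on special endomorphisms and prove the congruence. The global estimate is in \S\ref{global}, and \S\ref{quadratic} contains the counting results for quadratic forms. The diophantine bound is proved in \S\ref{dioph}. Archimedean and finite places are treated in \S\ref{arch} and \S\ref{finite}. The results on $\cM$ are deduced in \S\ref{proofs}, and Theorem \ref{k3} in \S\ref{applications}.

\subsection{Notations}
We put
\[
r=b+2=dn,\qquad r_0=d(n-2),\qquad \beta=\max(r_0/2,\,r/4).
\]
Thus $n\geq2$ and $\frac b2-\beta=\min(d-1,\frac{b-2}4)$. The bilinear form of $Q$ is $(v,v')=Q(v+v')-Q(v)-Q(v')$, and determinants refer to it. Unless we fix $\cY$, implied constants and $o(\cdot)$ terms depend only on $\eps$ and on the morphism $\cB\to\cM$ chosen in \S\ref{sec_RM}.

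\section{Special endomorphisms and real multiplication}\label{gspin}

\subsection{Special endomorphisms}\label{sec_special}
Let $\cA\to\cM$ be the Kuga--Satake abelian scheme. For a connected $\cM$-scheme $S$, the special endomorphisms form a positive definite lattice $V(\cA_S)\subset\End_{C(L)}(\cA_S)$, with $v\circ v=Q(v)$. Embed $L$ in an even unimodular lattice $L^\diamond$ of signature $(b^\diamond,2)$, with orthogonal complement $W$. We use the following facts from \cite[\S\S4.3--4.5]{AGHM}; see also \cite[\S2]{SSTT}.
\begin{enumerate}
\item[(a)] The Kuga--Satake scheme of $L^\diamond$ pulls back to $\cA^\diamond=\cA\otimes_{C(L)}C(L^\diamond)$ on $\cM$. We have $W\subset V(\cA^\diamond_S)$, and $V(\cA_S)$ is its orthogonal complement.
\item[(b)] An element of $\End_{C(L^\diamond)}(\cA_S^\diamond)$ is special if, at one geometric point, its realizations lie in those of $L^\diamond_\Q$.
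\item[(c)] The endomorphism bundle of the de Rham homology of $\cA^\diamond$ has a horizontal subbundle $\bfV^\diamond_{dR}$, which contains an isotropic line subbundle $\bomg$. Special endomorphisms give horizontal sections of the subbundle $F^0=\bomg^\perp$.
\item[(d)] If $\ell$ is invertible on $S$, the $\ell$-adic realization is an isometric embedding of $V(\cA_S)\otimes\Z_\ell$ in $L\otimes\Z_\ell$. Its cokernel is torsion free, since an endomorphism which kills $\cA_S[\ell]$ is divisible by $\ell$.
\item[(e)] The stack $\cZ(m)$ of special endomorphisms of norm $m$ is finite and unramified over $\cM$, and is \'etale locally defined by one equation.
\end{enumerate}

\subsection{Shimura subvarieties with real multiplication}\label{sec_RM}
Let $E$ be a totally real field acting on $V=L_\Q$ by self-adjoint operators. There is a unique $E$-bilinear form $\langle\,,\rangle$ on $V$ whose trace is $(\,,)$; put $q(v)=\frac12\langle v,v\rangle$. The space $V_\R$ is the orthogonal sum of the eigenspaces $V_\iota$ for $\iota:E\to\R$. If $E$ respects the Hodge structure of a point $[z,g]\in M(\C)$, then the negative plane of $z$ lies in one eigenspace $V_\tau$, which has signature $(n-2,2)$.

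Let $D_E$ be the component through $z$ of the period domain of $V_\tau$. For a small congruence subgroup $\Gamma$ of $\mathrm{Spin}(V,q)$, we get a smooth variety $M_E=\Gamma\backslash D_E$ of dimension $n-2$ and a finite morphism $M_E\to M$, both defined over a number field.

Suppose that $d\geq2$. Then $q$ is anisotropic, so $M_E$ is projective and $\bomg$ is ample on it. The Mumford--Tate groups of its points are anisotropic modulo center. Hence all its algebraic points have potentially good reduction everywhere \cite[Theorem 5]{MP2}, and extend to integral points of $\cM$ \cite[Proposition 2.1]{SSTT}. It follows that the normalization of $\cM$ in $M_E$ is proper over $\Z$. Indeed, a boundary point of a flat compactification of its coarse space would be the reduction of an algebraic point of $M_E$.

By Chow's lemma and \cite[Theorem 8.2]{dJ}, this normalization has an alteration $\cB$ which is a regular scheme, projective and flat over a ring of integers $\cO_{K_0}$, with geometrically connected fibers. We write $B$ for its generic fiber, and take $K_0$ large enough for all endomorphisms of $\cA$ over $M_{E,\C}$ to be defined over $B$. A $K$-point in the image of $M_E$ lifts to $B$ over an extension of bounded degree. Such an extension multiplies $[K:\Q]$ and the number of primes in Theorem \ref{main} by a bounded factor. So we may assume that $\cY\in\cB(\cO_K)$.

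If $d=1$, we put $\cB=\Spec\cO_K$, mapping to $\cM$ by $\cY$.

\subsection{The action of $E$ and a congruence}

\begin{lemma}\label{action}
There is an order $\cO\subset E$ which acts on $V(\cA_S)$ for every connected $\cB$-scheme $S$, compatibly with base change and with the realizations.
\end{lemma}

\begin{proof}
We may assume that $d\geq2$. Let $\mathcal C$ be the centralizer of the Lie algebra $\mathfrak{so}(V,q)$ in the Clifford algebra $C(V)$. Left multiplication by $\mathcal C$ commutes with $\Gamma$ and with the Hodge structures in $D_E$. So $\mathcal C$ acts on $\cA_B$ by quasi-endomorphisms, which extend to $\cB$ by normality.

Let $\gamma_\iota\in\mathcal C\otimes\R$ be the product of an orthogonal basis of $V_\iota$. Conjugation by $\gamma_\iota$ acts by one sign on $V_\iota$ and by the opposite sign on $V_\iota^\perp$. The projector onto $V_\iota$ is therefore $v\mapsto\frac12(v\pm\gamma_\iota v\gamma_\iota^{-1})$. By linear algebra over $\Q$, every $e\in E$ acts on $V$ by a formula
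\begin{equation}\label{formula}
ev=\sum_i s_i\,v\,t_i,\qquad s_i,t_i\in\mathcal C .
\end{equation}
For $e$ in a suitable order, the $s_i$ and $t_i$ can be chosen to be endomorphisms of $\cA_\cB$. We then define $ev$ by \eqref{formula} for $v\in V(\cA_S)$. Every geometric point of $\cB$ lifts to characteristic zero. By the comparison isomorphisms, \eqref{formula} preserves each realization of $V$ and induces the action of $e$ on it. So $ev$ is special by (a) and (b), and (d) shows that we obtain an action.
\end{proof}

By (d), this action is self-adjoint and $\dim_E V(\cA_S)_\Q\leq n$. Thus $V(\cA_S)$ carries forms $\langle\,,\rangle$ and $q$ as above. They are totally positive definite and take values in a fixed fractional ideal of $E$. We also write $\tau:E\to K_0$ for the character by which $E$ acts on $\bomg$.

\begin{lemma}\label{congruence}
There is an integer $c\geq1$ with the following property. Let $R$ be a discrete valuation ring of characteristic zero over $\cB$, let $J\subset R$ be a proper ideal, and let $v_1,\dots,v_j\in V(\cA_{R/J})$. Then the matrix $(c\,\tau\langle v_i,v_{i'}\rangle)$ is congruent modulo $J$ to a matrix over $R$ of rank at most $n-2$.
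\end{lemma}

\begin{proof}
Lift the de Rham realization of $v\in V(\cA_{R/J})$ to $\tilde v\in F^0_R$. Then $(\tilde v,W)\subset J$. Let $c_0=\det W$, and let $v^*$ be $c_0$ times the orthogonal projection of $\tilde v$ to $\bfV_{dR}=W^\perp$. Since $W\subset F^0_R$, we have $v^*\in F^0_R$ and $v^*\equiv c_0\tilde v\pmod J$. Pairings are anticommutators, so \eqref{formula} gives
\[
c_0^2(ev,v')\equiv(ev^*,v'^*)\pmod J\qquad(e\in\cO).
\]
Let $(e_l)$ be a basis of $\cO$, let $(e_l^\vee)$ be the dual basis for the trace, and let $c_1$ be a common denominator of the $e_l^\vee$. The projector onto the $\tau$-eigenspace $\bfV_{dR,\tau}$ is $\pi_\tau=\sum\tau(e_l^\vee)e_l$. With $c=c_0^2c_1$ we get
\begin{equation}\label{cong}
c\,\tau\langle v,v'\rangle\equiv c_1(\pi_\tau v^*,\pi_\tau v'^*)\pmod J .
\end{equation}
Over the fraction field, the right side is a pairing in $(F^0\cap\bfV_{dR,\tau})/\bomg$, which has dimension $n-2$.
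\end{proof}

Both proofs apply unchanged to a single integral point on whose Hodge structure a product of totally real fields acts by self-adjoint operators, with $n=\dim V_\tau$. We will use this in Lemma \ref{CM}.

\section{The global height}\label{global}

\subsection{Local terms}
By a \emph{place} we mean a prime $\fP$ or a complex embedding $\sigma$ of $K$. For a prime, put
\[
L_{\fP,k}=V(\cA_{\cO^{\mathrm{nr}}_\fP/\fP^k}),\qquad L_\fP=L_{\fP,1},\qquad w_\fP=\frac{\log\Nm\fP}{[K:\Q]},
\]
and $\delta_\fP(v)=w_\fP\max\{k:v\in L_{\fP,k}\}$ for nonzero $v\in L_\fP$.

Fix a smooth non-increasing function $\varphi$ on $\R_{>0}$ with $\varphi(t)=-\frac12\log t$ for $t\leq\frac12$ and $\varphi(t)=0$ for $t\geq1$. For an embedding $\sigma$, let $L_\sigma$ be the Betti lattice of $\cY^\sigma$. Let $z$ be its period point and $v_z$ the projection of $v$ to the negative plane of $z$. For $v\in L_\sigma$ with $Q(v)>0$, put
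\[
\delta_\sigma(v)=\frac1{[K:\Q]}\,\varphi\Bigl(\frac{|Q(v_z)|}{Q(v)}\Bigr).
\]
For every place $u$, define
\[
I_u(m)=\sum_{v\in L_u,\ Q(v)=m}\delta_u(v),\qquad I(m)=\sum_uI_u(m).
\]
By \cite[Lemma 7.2]{SSTT}, $I_\fP(m)=w_\fP\,(\cY.\cZ(m))_\fP$.

We normalize Green functions as $-\log\|s\|$ and divide heights by $[K:\Q]$. The function $g_m(z)=\sum_{Q(v)=m}\varphi(|Q(v_z)|/m)$ is a Green function for $\cZ(m)$, and $I(m)$ is the height of $\cY$ with respect to $(\cZ(m),g_m)$. Since $B(\C)$ is compact, we may keep $z$ in a compact set and $L_\sigma$ in a finite list. The vectors which contribute to $g_m$ then have Euclidean length $O(\sqrt m)$. Each adds a bounded form to the curvature, because that form depends continuously on $v/\sqrt m$.

For fixed $0<t\leq1$ and $m\geq m_0(t)$, we have
\begin{equation}\label{HB}
\#\{v\in L_\sigma:Q(v)=m,\ |Q(v_z)|\leq tm\}\ll t\,m^{b/2},
\end{equation}
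with a constant independent of $t$. For one $z$ this is \cite[Corollary 4.12 and Proposition 4.13]{SSTT}. It is uniform in $z$ by compactness, since the region for $(z',t)$ lies in the region for $(z,2t)$ when $z'$ is near $z$.

\subsection{Asymptotic estimate}
For an even lattice $\Lambda$ of rank $r$ with local densities $\mu_p(\Lambda,m)$, put
\begin{equation}\label{eis}
a_\Lambda(m)=\frac{(2\pi)^{r/2}\,m^{b/2}}{\Gamma(r/2)\,|\det\Lambda|^{1/2}}\prod_p\mu_p(\Lambda,m),\qquad a(m)=a_L(m).
\end{equation}
In the notation of \cite{SSTT}, $a(m)=|c(m)|/2$. We have $\mu_p(L,m)\geq\frac12$ and $a(m)\asymp m^{b/2}$ by \cite[Lemma 4.6 and \S3.3]{SSTT}.

Let $h$ be the height of $\cY$ with respect to $\bomg$ and its Petersson metric, and put $H=\max(1,h)$. By ampleness, $h$ is bounded below, and any height attached to a line bundle on $M_E$ is $O(H)$.

\begin{proposition}\label{total}
We have
\[
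I(m)=a(m)\bigl(\tfrac12\log m+h\bigr)+O\bigl(m^{b/2}\log\log3m+m^{r/4}H\bigr).
\]
\end{proposition}

\begin{proof}
Let $\Phi_m$ be Bruinier's function, as in \cite[\S5.1]{SSTT}. Its singularity is $-2\sum\log|Q(v_z)|$, so in our normalization the Green function for $\cZ(m)$ is $\frac14\Phi_m$. By \cite[Theorem 9.4.1]{HM}, the classes $(\cZ(m),\frac14\Phi_m)$ are coefficients of a modular form of weight $r/2$ with values in $\widehat{\Pic}(\cM)_\Q$ and constant term $\overline\bomg^\vee$. Split off the Eisenstein series as in \cite[Proposition 3.2]{SSTT}. The class becomes $a(m)\overline\bomg$ plus a combination of fixed classes, whose coefficients come from cusp forms and are $O(m^{r/4})$. So its height at $\cY$ is $a(m)h+O(m^{r/4}H)$, and its curvature on $B(\C)$ is $O(m^{b/2})$.

At a fixed Hodge-generic point, \cite[Propositions 5.1 and 5.4]{SSTT} and \eqref{HB} give
\begin{equation}\label{green}
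\tfrac14\Phi_m=g_m-\tfrac14b'_m+O(m^{b/2}),
\end{equation}
where $b_m'$ is the constant written $b'_m(k/2)$ there. The function $\frac14\Phi_m-g_m$ is smooth on $B(\C)$ and its Laplacian is $O(m^{b/2})$. Its oscillation on each component is thus $O(m^{b/2})$, and \eqref{green} holds uniformly.

It remains to see that $b'_m=2a(m)(\log m+O(\log\log3m))$. This is shown in the proof of \cite[Proposition 5.2]{SSTT}, with $m$ in a fixed square class when $b$ is odd. That restriction is not needed. The Euler product for the Eisenstein coefficients \cite[Proposition 3.2]{BK} gives
\[
\frac{b'_m}{2a(m)}=\log m+O(1)-2\sum_p\frac{p^{1-r}\mathrm L_m^{(p)\prime}(p^{1-r})}{\mathrm L_m^{(p)}(p^{1-r})}\log p,
\]
with the polynomials $\mathrm L^{(p)}_m$ of \cite[\S5.2]{SSTT}. If $p\mid2m\det L$, the fraction is $O(1/p)$ by \cite[Proposition 4.1]{SSTT}. Otherwise it equals $1-\mu_p(L,m)^{-1}=O(p^{-2})$.
\end{proof}

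The singular series $\prod_p\mu_p(L,m)$ is $1$ plus a uniformly convergent series of periodic functions of $m$ with mean zero. Summing Proposition \ref{total} therefore gives, as $N\to\infty$,
\begin{equation}\label{average}
N^{-r/2}\sum_{m\geq1}I(m)e^{-2\pi m/N}=|\det L|^{-1/2}\bigl(\tfrac12\log N+h+o(\log N+H)\bigr).
\end{equation}

\section{Uniform results on quadratic forms}\label{quadratic}

Let $(\Lambda,Q)$ be a positive definite even lattice of rank at most $r$. We write $R_\Lambda(m)$ for its number of vectors of norm $m$, and $1\leq\lambda_1\leq\lambda_2\leq\cdots$ for the successive minima of $\sqrt Q$. Put $\Delta_j=\lambda_1\cdots\lambda_j$ and $\Delta_0=1$. The methods of this section are classical. What matters is that the constants do not depend on $\Lambda$.

\subsection{Upper bounds}
Suppose that $\cO$ acts on $\Lambda$ by self-adjoint operators. We can choose $v_1,v_2,\ldots\in\Lambda$, independent over $E$, with $\sqrt{Q(v_i)}\leq\lambda_{d(i-1)+1}$. Multiplying them by a basis of $\cO$ shows that
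\begin{equation}\label{blocks}
\sqrt{Q(v_i)}\leq\lambda_{d(i-1)+1}\asymp\lambda_{di}.
\end{equation}

\begin{lemma}\label{crude}
\begin{enumerate}
\item If $\Lambda$ has rank $j\geq2$ and $\lambda_j\ll\sqrt m$, then
\[
R_\Lambda(m)\ll m^{j/2-1+\eps}\Delta_j^{-1+2/j}.
\]
\item If $\cO$ acts on $\Lambda$ as above, with $\dim_E\Lambda_\Q\leq n$, and if $\tr\nu\leq m$, then $\Lambda$ has $O(m^{r_0/2+\eps})$ vectors with $q(v)=\nu$.
\item The same bound holds for the vectors of length $O(\sqrt m)$ in $L_\sigma$ with $q(v)=\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha,\gamma\in\cO_E$, with $\alpha$ totally positive and $|\Nm\gamma|\leq m^{O(1)}$. Then $x^2+\alpha y^2=\gamma$ has $O(m^\eps)$ solutions in $\cO_E$. Indeed, for $\gamma\neq0$ the ideal $(x+y\sqrt{-\alpha})$ divides $\gamma$, and it determines the solution up to a root of unity. After completing squares, this bounds the number of solutions once all coordinates but two are fixed.

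For (1), apply this over $\Q$ in a reduced basis. There are $O(m^{j/2-1}\lambda_1\lambda_2/\Delta_j)$ choices for the last $j-2$ coordinates, and $\lambda_1\lambda_2\leq\Delta_j^{2/j}$.

For (2), we may assume that the solutions span $\Lambda_\Q$ over $E$, so that all minima are $O(\sqrt m)$. By \eqref{blocks} and Minkowski's theorem, $\bigoplus\cO v_i$ has bounded index in $\Lambda$ and its obvious $\Z$-basis is almost orthogonal. So the coordinates of a solution in the basis $(v_i)$ have bounded denominators and conjugates $O(\sqrt m)$. Each coordinate takes $O(m^{d/2})$ values, and at most $n-2$ of them need to be fixed.

For (3), argue likewise in a fixed orthogonal $E$-basis whose first two vectors span a plane that is definite at every real place.
\end{proof}

\subsection{An asymptotic formula}
Let $g(c)$ be the order of the $c$-torsion of $\Lambda^\vee/\Lambda$.

\begin{lemma}\label{circle}
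Let $\Lambda$ have rank $r$, and suppose that $\sum_{c\leq T}g(c)^{1/2}\leq GT$ for all $T\geq1$. Then
\[
R_\Lambda(m)=a_\Lambda(m)+O\Bigl(Gm^\eps\Bigl(m^{r/4}+\sum_{0\leq j<r}\frac{m^{j/2-1}}{\Delta_j}\Bigr)\Bigr).
\]
Moreover $|\mu_p(\Lambda,m)-1|\leq\sum_{i\geq1}p^{i(1-r/2)}g(p^i)^{1/2}$, also when $\Lambda$ is indefinite.
\end{lemma}

\begin{proof}
Write $\mathbf e(x)=e^{2\pi ix}$ and $\vartheta_\Lambda(z)=\sum_v\mathbf e(Q(v)z)$. We integrate $\vartheta_\Lambda(z)\mathbf e(-mz)$ over a period at height $1/m$, using the Farey arcs of order $C=\lfloor\sqrt m\rfloor$. The arc at $a/c$ consists of points $a/c+\zeta$ with $\zeta=t+i/m$. It contains the range $|t|\leq1/(2cC)$ and lies in the range $|t|\leq1/(cC)$. Poisson summation gives
\[
\vartheta_\Lambda\Bigl(\frac ac+\zeta\Bigr)=\frac{(-i\zeta)^{-r/2}}{c^r\sqrt{\det\Lambda}}\sum_{u\in\Lambda^\vee}S(u)\,\mathbf e\Bigl(\frac{-Q(u)}{c^2\zeta}\Bigr),\quad
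S(u)=\sum_{v\in\Lambda/c\Lambda}\mathbf e\Bigl(\frac{aQ(v)+(u,v)}c\Bigr).
\]
Squaring shows that $|S(u)|^2\leq c^rg(c)$, which implies the bound for $\mu_p$.

The terms $u=0$ give $a_\Lambda(m)$ once the integrals are extended to all $t$ and the sum to all $c$. Since $r>4$, the cost of doing so is
\[
\ll\sum_{c\leq C}c^{1-r/2}g(c)^{1/2}(cC)^{r/2-1}+m^{r/2-1}\sum_{c>C}c^{1-r/2}g(c)^{1/2}\ll Gm^{r/4}.
\]

For the other terms put $y=1/(mc^2|\zeta|^2)$, so that $1\ll y\leq m/c^2$. The minima of $\Lambda^\vee$ are comparable to the $1/\lambda_j$. Hence $\Lambda^\vee$ has $O(\sum_{j<r}x^{r-j}\Delta_r/\Delta_j)$ nonzero vectors of length at most $x$. Since $\Delta_r\asymp\sqrt{\det\Lambda}$, the terms $u\neq0$ add up to
\[
\ll g(c)^{1/2}(my)^{r/4}\sum_{j<r}\frac{y^{(j-r)/2}}{\Delta_j}.
\]
For given $c$, the points with $y\geq y_0$ have total measure $O((my_0)^{-1/2})$, and they exist only if $c\leq\sqrt{m/y_0}$. So a dyadic range $y\asymp y_0$ contributes
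\[
\ll Gm^{r/4}\sum_{j<r}\frac{y_0^{j/2-1-r/4}}{\Delta_j}.
\]
Each summand is largest at $y_0\asymp1$ or at $y_0\asymp m$, and there are $O(\log 2m)$ ranges.
\end{proof}

\section{A sharper diophantine bound}\label{dioph}

The aim of this section is the following estimate.

\begin{theorem}\label{liouville}
Assume that $n\geq3$. For every place $u$ and every $v\in L_u$ with $Q(v)=m>0$, we have $\delta_u(v)\ll m^{\beta+\eps}H$.
\end{theorem}

If $d=1$, then $\beta=b/2$ and this follows from Proposition \ref{total}, as in \cite{SSTT}. Assume now that $d\geq2$ and $n\geq3$. Over $\cB$ we have a decomposition into effective Cartier divisors
\[
\cZ(m)=\sum_{\tr\nu=m}\cZ(\nu),
\]
where $\nu\in E$ is totally positive and $\cZ(\nu)$ is the locus $q(v)=\nu$. Let $g_\nu$ be the part of $g_m$ with $q(v)=\nu$, and put $\widehat\cZ(\nu)=(\cZ(\nu),g_\nu)$. By Lemma \ref{crude}(3), its curvature is $O(m^{r_0/2+\eps})$. If a point $Y\in B(K)$ does not lie on $\cZ(\nu)$, its height with respect to $\widehat\cZ(\nu)$ is
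\begin{equation}\label{Inu}
h_\nu(Y)=\sum_u\ \sum_{v\in L_u,\ q(v)=\nu}\delta_u(v),
\end{equation}
where the local terms are those of $Y$. Throughout, $m=\tr\nu$.

\subsection{The height of a CM point}

\begin{lemma}\label{CM}
There are two algebraic points of $B$ such that, for every $\nu$, one of them, $Y_0$, satisfies $h_\nu(Y_0)\ll m^{r_0/2+\eps}$.
\end{lemma}

\begin{proof}
If $n$ is even, put $V_0=V$. If $n$ is odd, fix two vectors whose $q$-norms are totally positive and lie in different square classes. Let $w$ be one of them with $\nu\notin q(w)E^{\times2}$, and put $V_0=(Ew)^\perp$.

By Hilbert's irreducibility theorem and real approximation, there is $\psi\in\mathfrak{so}(V_0,q)$ whose characteristic polynomial is irreducible over $E$ and has purely imaginary roots at all real places. Then $E(\psi)$ is a CM field. Its real subfield $F=E(\psi^2)$ acts by self-adjoint operators, and $\dim_FV_0=2$. The real eigenplanes of $F$ are definite, and exactly one is negative. That plane defines a CM point of $M_E$, which we lift to $Y_0\in B(\overline\Q)$. Its rational Hodge classes are $0$ or $Ew$, so $Y_0\notin\cZ(\nu)$.

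The period points of the conjugates of $Y_0$ are algebraic. By Liouville's inequality, each archimedean term in \eqref{Inu} is $O(\log 2m)$. There are $O(m^{r_0/2+\eps})$ such terms by Lemma \ref{crude}(3).

At finite places we apply Lemmas \ref{action} and \ref{congruence} to $Y_0$ and the algebra $F$, or $F\times E$ if $n$ is odd. Write a special endomorphism with $q(v)=\nu$ as $v=v_0+\alpha w$, omitting $\alpha w$ for even $n$. Let $\xi\in F$ be the $F$-valued norm of $v_0$. Then $\alpha$ and $\xi$ lie in fixed fractional ideals, and
\[
\tr_{F/E}\xi+\alpha^2q(w)=\nu .
\]
The choice of $w$ forces $v_0\neq0$, so $\xi$ is totally positive. There are $O(m^{d/2})$ possible $\alpha$ when $n$ is odd, and then $O(m^{d(\lfloor n/2\rfloor-1)})$ possible $\xi$. In both parities this gives $O(m^{r_0/2})$ pairs $(\alpha,\xi)$.

Fix such a pair. At each prime it comes from $O(m^\eps)$ vectors $v$, by Lemma \ref{crude}(2) for a binary space over $F$. If one of them lies in $L_{\fP,k}$, then Lemma \ref{congruence} with $n=2$ shows that $\fP^k$ divides $c\,\tau(\xi)\neq0$. Since $\Nm\xi\leq m^{O(1)}$, the pair contributes $O(m^\eps\log 2m)$ to the sum over all primes.
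\end{proof}

\subsection{Vertical components}

\begin{lemma}\label{vertical}
Let $\mathcal V$ be a fixed irreducible component of a closed fiber of $\cB$. The multiplicity of $\mathcal V$ in $\cZ(\nu)$ is $O(m^{r_0/2+\eps})$.
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $\cB$ at the generic point of $\mathcal V$, and let $p$ be its residue characteristic. The multiplicity is a sum over the special endomorphisms $v$ over the residue field with $q(v)=\nu$. Each contributes the length of the largest quotient of $R$ to which it lifts. By Lemma \ref{crude}(2), it is enough to show that $j\ll\log2m$ whenever $v$ lifts to $R/p^j$.

Fix a generator $s$ of $\bomg_R$. Fix derivations $\partial_1,\dots,\partial_{n-2}$ of $R$ which form a basis of the tangent space at the generic point of $B$. By the Kodaira--Spencer isomorphism on $M_E$, the $\nabla_{\partial_i}s$ form a basis of the nondegenerate space $(F^0\cap\bfV_{dR,\tau})/\bomg$ over the fraction field.

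Take $v^*$ as in Lemma \ref{congruence}, with $J=p^jR$. It is horizontal modulo $p^j$, and $(v^*,s)=0$. Differentiating gives $(v^*,\nabla_{\partial_i}s)\in p^jR$. Now $(\pi_\tau v^*,\pi_\tau v^*)$ is a fixed quadratic expression in these numbers. By \eqref{cong}, $\tau(\nu)$ is divisible by $p^{j-O(1)}$. Hence $p^j\ll\Nm\nu\leq m^d$.
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}
By Yuan--Zhang--Zhang \cite[Theorem 1.3]{YZZ}, the classes of the divisors $\cZ(\nu)$ in $\Pic(M_E)\otimes\C$ are Fourier coefficients of a holomorphic Hilbert modular form of parallel weight $n/2$. They span a space of finite dimension; let the classes of the $\cZ(\nu_i)$ be a basis. The trivial bounds for Eisenstein series and cusp forms show that the coordinates $x_i\in\Q$ of $\cZ(\nu)$ satisfy
\[
x_i\ll(\Nm\nu)^{n/2-1+\eps}+(\Nm\nu)^{n/4}.
\]
So, after renaming $\eps$, they are $O(U)$ with $U=m^{\beta+\eps}$. It follows that $\widehat\cZ(\nu)-\sum x_i\widehat\cZ(\nu_i)$ is $\Q$-linearly equivalent to a pair $(\cW,f)$, where $\cW$ is vertical and $f$ is smooth. We claim that the height attached to $(\cW,f)$ is constant up to $O(U)$.

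The Laplacian of $f$ is $O(U)$, so $f$ is constant up to $O(U)$ on each component of $B(\C)$. On an irreducible fiber, $\cW$ is a multiple of the fiber. Consider one of the finitely many reducible fibers, with components $\mathcal V_j$, and fix an ample line bundle $\mathcal H$ on $\cB$. The horizontal part of $\cZ(\nu)$ has nonnegative intersection with each $\mathcal V_j\cdot\mathcal H^{n-3}$. A positive combination of these numbers is its degree on $B$, which is $O(U)$. With Lemma \ref{vertical}, we get $\cW\cdot\mathcal V_j\cdot\mathcal H^{n-3}=O(U)$. By Zariski's lemma, the kernel of the matrix $(\mathcal V_j\cdot\mathcal V_{j'}\cdot\mathcal H^{n-3})$ is spanned by the fiber. So on this fiber $\cW$ is a multiple of the fiber plus a divisor with coefficients $O(U)$. This proves the claim.

Comparing $\cY$ with the point $Y_0$ of Lemma \ref{CM}, we obtain
\[
h_\nu(\cY)=h_\nu(Y_0)+\sum_ix_i\bigl(h_{\nu_i}(\cY)-h_{\nu_i}(Y_0)\bigr)+O(U)\ll UH .
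\]
All terms of \eqref{Inu} are nonnegative, so the theorem follows when $q(v)$ is totally positive.

Otherwise $u$ is archimedean, and we may assume that $|Q(v_z)|\leq m$. Since $q$ is anisotropic, $q(v)$ is negative at the indefinite place of $E$. Its absolute value there is at most $|Q(v_z)|$, and its conjugates are $O(m)$. Hence $|Q(v_z)|\gg m^{1-d}$ and $\delta_u(v)\ll\log 2m$. \qed

\subsection{A packing estimate}
We will use Theorem \ref{liouville} through the next lemma. The idea of applying a diophantine bound to differences of vectors is from \cite[\S\S6.2, 7.2]{SSTT}.

\begin{lemma}\label{packing}
Let $u$ be a place and $N\geq2$. For each $t>0$, let $\Omega_t$ be a set of nonzero vectors of length $O(\sqrt N)$ in $L_u$, whose $E$-span has dimension at most $n-2$. Suppose that every nonzero difference $y$ of elements of $\Omega_t\cup\{0\}$ has length $\asymp\sqrt{Q(y)}$ and satisfies $\delta_u(y)\geq t$. Then $\int_0^\infty|\Omega_t|\,dt\ll N^{\beta+\eps}H$.
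\end{lemma}

\begin{proof}
If $n=2$ the sets are empty. Otherwise, suppose that $\Omega_t\neq\emptyset$ and let $\mu$ be the least value of $Q(y)$. Then $1\leq\mu\ll N$, and $t\ll\mu^{\beta+\eps}H$ by Theorem \ref{liouville}. Packing balls in a real space of dimension at most $r_0$ gives
\[
|\Omega_t|\ll(N/\mu)^{r_0/2}\ll(N/\mu)^{\beta+\eps}\ll N^{\beta+\eps}\min(1,H/t).
\]
Integrate this over $t\ll N^{\beta+\eps}H$.
\end{proof}

\section{Bounding the archimedean contribution}\label{arch}

\begin{proposition}\label{archprop}
For any set $\cD$ of integers in $[N,2N]$, as $N\to\infty$,
\[
\sum_{m\in\cD}\sum_\sigma I_\sigma(m)=o\bigl(|\cD|N^{b/2}\log N\bigr)+O\bigl([K:\Q]N^{\beta+\eps}H\bigr).
\]
\end{proposition}

\begin{proof}
Fix a large constant $C$. For $Q(v)\in[N,2N]$, the number $\varphi_v=[K:\Q]\delta_\sigma(v)$ satisfies
\[
\varphi_v\leq\min\bigl(\varphi_v,(C+1)\log N\bigr)+\max\bigl(0,-\tfrac12\log|Q(v_z)|-C\log N\bigr).
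\]
Fix $0<t<1$. By \eqref{HB}, the sum of the first terms over $Q(v)=m$ is $O(m^{b/2}(\varphi(t)+t\log N))$ for large $N$. Since $t$ is arbitrary, it is $o(m^{b/2}\log N)$.

After division by $[K:\Q]$, the sum of the second terms over all $v$ is $\int_0^\infty|\Omega_t|\,dt$, where
\[
\Omega_t=\bigl\{v\in L_\sigma:Q(v)\in\cD,\ -\tfrac12\log|Q(v_z)|\geq C\log N+[K:\Q]t\bigr\}.
\]
Take $n-1$ vectors of $\Omega_t$. At the indefinite place of $E$, they are within $O(N^{-C})$ of a subspace of dimension $n-2$. So the coordinates of their exterior product over $E$ are $O(N^{n/2-C})$ at that place and $O(N^{n/2})$ at the others. These coordinates lie in a fixed fractional ideal, so they vanish if $C>r$ and $N$ is large. Thus $\Omega_t$ spans at most $n-2$ dimensions over $E$.

A nonzero difference $y$ of elements of $\Omega_t\cup\{0\}$ has $|Q(y_z)|\leq4N^{-2C}e^{-2[K:\Q]t}$. Hence $Q(y)$ is positive and comparable to the squared length of $y$, and $\delta_\sigma(y)\geq t$. We conclude by Lemma \ref{packing}.
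\end{proof}

\section{Bounding the contribution from finite places}\label{finite}

\subsection{The lattices of special endomorphisms}
We have $I_\fP(m)=w_\fP\sum_{k\geq1}R_{L_{\fP,k}}(m)$. If $\fP$ lies over $p$ with ramification index $e$, we say that the pair $(\fP,k)$ has \emph{weight} $w_\fP$ and \emph{level} $\Pi=p^{\lceil k/e\rceil}$. Since the local degrees above $p$ add up to $[K:\Q]$,
\begin{equation}\label{weights}
\text{the pairs of level $p^j$ have total weight $\log p$.}
\end{equation}

\begin{lemma}\label{minima}
Let $\Lambda$ be an $\cO$-stable sublattice of $L_{\fP,k}$. Then $\Delta_j\gg\Pi^{(j-r_0)/2d}$ whenever $r_0\leq j\leq\operatorname{rank}\Lambda$.
\end{lemma}

\begin{proof}
Let $i$ be $n-1$ or $n$, take $v_1,\dots,v_i$ as in \eqref{blocks}, and consider the matrix $(c\langle v_l,v_{l'}\rangle)$. Let $\mathfrak p$ be the prime of $E$ below $\fP$ under $\tau$. By Lemma \ref{congruence}, at least $i-n+2$ elementary divisors of this matrix over $\cO_{E,\mathfrak p}$ map into $\fP^k$. So $\Pi^{i-n+2}$ divides the norm of its determinant. This norm is nonzero, and it is $O(\Delta_{di}^2)$ by Hadamard's inequality. This proves the lemma for $j=r_0+d$ and $j=r_0+2d$. The case $j=r_0$ is trivial, and \eqref{blocks} gives the intermediate values.
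\end{proof}

Suppose that $\Lambda=L_{\fP,k}$ has rank $r$. By \S\ref{sec_special}(d), it is isometric to $L$ over $\Z_\ell$ for all $\ell\neq p$. So $\det\Lambda=\rho^2\det L$, where $\rho$ is a power of $p$, and
\begin{equation}\label{ratio}
a_\Lambda(m)=\frac{a(m)}\rho\cdot\frac{\mu_p(\Lambda,m)}{\mu_p(L,m)} .
\end{equation}
Lemma \ref{minima} gives $\rho\gg\Pi$. Fix a large constant $p_0>2\det L$, and call the pair \emph{superspecial} if $p>p_0$ and $\rho=p$. Such a pair has level $p$. Every other pair of rank $r$ has $\rho\gg\max(\Pi,p^2)$.

\begin{lemma}\label{fullrank}
Let $\Lambda=L_{\fP,k}$ have rank $r$, with $\lambda_r\ll\sqrt N$, and let $m\in[N,2N]$.
\begin{enumerate}
\item If the pair is superspecial, then
\[
R_\Lambda(m)=\frac{a(m)}p+O\Bigl(\frac{N^{b/2}}{p^{3/2}}+N^{r/4+\eps}+N^{b/2+\eps}\sum_{i=1}^{2d}N^{-i/2}p^{-1+i/2d}\Bigr).
\]
\item Otherwise $R_\Lambda(m)\ll N^{b/2}\max(\Pi,p^2)^{-5/9}$.
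\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $g(c)^{1/2}\ll\gcd(c,p)$, so Lemma \ref{circle} applies with $G=O(1)$. It shows that both densities in \eqref{ratio} are $1+O(p^{-1/2})$. Its error term is bounded by Lemma \ref{minima}, with $j=r-i$.

In (2), we show that $R_\Lambda(m)\ll N^{b/2}\rho^{-5/9}$. If $\rho\geq N^{1/8}$, Lemma \ref{crude}(1) gives $R_\Lambda(m)\ll N^{b/2+\eps}\rho^{-3/5}$, which is enough. If $\rho<N^{1/8}$, use Lemma \ref{circle} with $G\ll\rho$. The error is $O(\rho N^{b/2-1/4+\eps})$, which is acceptable. Moreover
\[
g(p^i)^{1/2}\ll\min(p^{ir/2},\rho)\leq p^{5ir/18}\rho^{4/9}.
\]
Since $r\geq5$, this gives $\mu_p(\Lambda,m)\ll\rho^{4/9}$, and \eqref{ratio} bounds the main term.
\end{proof}

\subsection{Superspecial primes}
For a set $S$ of primes, let $\Sigma(S)$ be the sum of $w_\fP/p$ over the superspecial pairs $(\fP,k)$ with $\fP\in S$.

\begin{lemma}\label{superspecial}
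If $|S|\leq T$, then $\Sigma(S)\leq\log T+O(1)$. Moreover, as $T\to\infty$,
\[
\Sigma(S)\leq\tfrac1r\log T+h+o(\log T+H).
\]
\end{lemma}

\begin{proof}
By \eqref{weights}, the primes of $S$ with $p>T\log T$ contribute $O(1)$, and so we may discard them. For the first bound, $\Sigma(S)$ is at most the sum of $\log p/p$ over at most $T$ distinct primes. That sum is at most $\log T+\log\log 3T+O(1)$, by Mertens' theorem. The primes with $T<p\leq T\log T$ account for the middle term, which we absorb as follows: in what comes next the first bound is only used in the form
\begin{equation}\label{mertens}
\Sigma(S)\leq(1+o(1))\log T .
\end{equation}

For the second bound, choose $N$ with $N^{r/2}=T\log T$. By Poisson summation, a superspecial lattice satisfies
\[
N^{-r/2}\sum_{m\geq1}R_\Lambda(m)e^{-2\pi m/N}\geq\frac{|\det L|^{-1/2}}p-N^{-r/2}.
\]
Sum this with weights over the superspecial pairs with $p\leq T\log T$, whose total weight is $O(N^{r/2})$. The left side is bounded by \eqref{average}, and the claim follows.
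\end{proof}

\subsection{The estimate for a set of primes}

\begin{proposition}\label{finprop}
Fix $\eta>0$. Let $S$ be a set of at most $N^{-\eta}\min(N^{d-1/2},N^{(b-2)/4})$ primes, and let $\cD$ be a set of integers in $[N,2N]$. Then
\[
\sum_{m\in\cD}\sum_{\fP\in S}I_\fP(m)\leq\bigl(\Sigma(S)+O_\eta(1)\bigr)\sum_{m\in\cD}a(m)+O\bigl(|S|N^{\beta+\eps}H\bigr).
\]
\end{proposition}

\begin{proof}
Put $s=|S|$. For a pair $(\fP,k)$, let $\Lambda$ be the intersection of $L_{\fP,k}$ with the $E$-span of its vectors of norm at most $2N$. All minima of $\Lambda$ are $O(\sqrt N)$. We sort the pairs according to $i=\dim_E\Lambda_\Q$. If $i\geq n-1$, then $\Pi\leq N^{O(1)}$ by Lemma \ref{minima}. We will use that, for $0\leq\alpha<1$, the sum of $p^{-\alpha}$ over at most $s$ primes is $O(s^{1-\alpha})$.

\emph{First case: $i\leq n-2$.} Fix $\fP$. For $(k-1)w_\fP<t\leq kw_\fP$, let $\Omega_t$ be the set of $v\in L_{\fP,k}$ with $Q(v)\in\cD$ if the pair $(\fP,k)$ is in this case, and let $\Omega_t$ be empty otherwise. Lemma \ref{packing} bounds the contribution of $\fP$ by $O(N^{\beta+\eps}H)$.

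\emph{Second case: $i=n-1$.} Put $\kappa=\frac12+\frac1{r-d}<1$. Lemmas \ref{crude}(1) and \ref{minima} give $R_\Lambda(m)\ll N^{(b-d)/2+\eps}\Pi^{\kappa-1}$. By \eqref{weights}, these pairs contribute $O(N^{(b-d)/2+2\eps}s^\kappa)$ for each $m$. One checks that $(d-\frac12)\kappa\leq\frac d2$ if $n\geq5$, and that $\frac{b-2}4\kappa\leq\frac d2$ if $n\leq4$. So $s^\kappa\leq N^{(d-\eta)/2}$, and the contribution is $O(N^{b/2})$ once $\eps$ is small.

\emph{Third case: $i=n$.} By Lemma \ref{fullrank}(2) and \eqref{weights}, the pairs which are not superspecial contribute, for each $m$,
\[
\ll N^{b/2}\sum_p\sum_{j\geq1}\frac{\log p}{\max(p^j,p^2)^{5/9}}\ll N^{b/2}.
\]
By Lemma \ref{fullrank}(1), the superspecial pairs contribute at most
\[
a(m)\Sigma(S)+O\Bigl(N^{b/2}+sN^{r/4+2\eps}+N^{b/2+2\eps}\sum_{l=1}^{2d}(s/N^d)^{l/2d}\Bigr).
\]
Since $\frac{b-2}4+\frac r4=\frac b2$, the error is $O(N^{b/2})$ once $\eps$ is small.
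\end{proof}

\section{Proof of the main theorem}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be the set of primes at which $\cY$ meets some $\cZ(m)$ with $m\in\cD$. Suppose that, for some fixed $\eta>0$,
\begin{equation}\label{contra}
|S|+[K:\Q]\leq N^{-\eta}\min\bigl(|\cD|N^{d-1},N^{(b-2)/4}\bigr).
\end{equation}
We show that $N$ is bounded. Put $A=\sum_{m\in\cD}a(m)\asymp|\cD|N^{b/2}$. By Proposition \ref{total},
\[
\sum_{m\in\cD}I(m)=A\bigl(\tfrac12\log N+h+o(\log N+H)\bigr).
\]
Only the archimedean places and the primes of $S$ contribute to this sum. Since $|\cD|\leq N^{1/2}$, Proposition \ref{finprop} applies. By \eqref{contra} and the definition of $\beta$, we have $(|S|+[K:\Q])N^{\beta+\eps}=o(A)$ for $\eps<\eta$. So Propositions \ref{archprop} and \ref{finprop} yield
\begin{equation}\label{final}
\tfrac12\log N+h\leq\Sigma(S)+o(\log N+H).
\end{equation}
Take $T=N^{d-1/2}\geq|S|$. By \eqref{mertens}, $\Sigma(S)\ll\log N$, and then \eqref{final} shows that $H\ll\log N$. Now the second bound of Lemma \ref{superspecial} gives
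\[
\tfrac12\log N\leq\frac{d-\frac12}{r}\log N+o(\log N).
\]
This fails for large $N$, because $r\geq2d$. All estimates depend only on $\eta$ and $\cB\to\cM$, which proves the uniformity for $d\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{single}]
For (1), take $N=m$ and $\cD=\{m\}$. For (2), fix $\cY$ and $S$. Then $\Sigma(S)=O(1)$, and $\beta<b/2$ because $d\geq2$. By Propositions \ref{archprop} and \ref{finprop}, the archimedean places and the primes of $S$ contribute $o(m^{b/2}\log m)$ to $I(m)$. Proposition \ref{total} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Fix $\cY$ and a small $\eta>0$. Here $\beta=r_0/2$. For a positive definite lattice $\Lambda$ of rank at most $r$, put
\[
f_\Lambda(N)=N^{-r/2}\sum_{m\geq1}R_\Lambda(m)e^{-2\pi m/N}.
\]
By Poisson summation, $f_\Lambda(N)+N^{-r/2}$ is non-increasing in $N$. Hence
\begin{equation}\label{monotone}
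f_\Lambda(N)-f_\Lambda(N^{1-\eta})\leq N^{-(1-\eta)r/2}.
\end{equation}
Let $f(N)$ be the sum of $w_\fP f_{L_{\fP,k}}(N)$ over all pairs. By \eqref{average} and Proposition \ref{archprop}, applied on dyadic intervals, $f(N)\sim\frac12|\det L|^{-1/2}\log N$. So $f(N)-f(N^{1-\eta})\to\infty$.

Call a pair \emph{short} if its lattice has a nonzero vector of norm at most $N^{1+\eta}$. Since $I(m)$ grows polynomially, the other pairs contribute $o(1)$ to $f(N)$. By \eqref{monotone}, the short pairs have total weight at least $N^{(1-\eta)r/2}$ for large $N$. By Theorem \ref{liouville}, the short pairs at any one prime have total weight at most $N^{r_0/2+O(\eta)}$.

So there are at least $N^{d-O(\eta)}$ primes with a short pair, and each satisfies $\log\Nm\fP\leq N^{r_0/2+O(\eta)}$. Since $d/(r_0/2)=2/(n-2)$, the theorem follows.
\end{proof}

\section{Application to K3 surfaces}\label{applications}

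\begin{proof}[Proof of Theorem \ref{k3}]
Give $T=T(X)$ the form $Q(v)=-\frac12v^2$, of signature $(dn-2,2)$. Choose a maximal lattice $L\supset T$ and an integer $c\geq1$ with $cL\subset T$. We may replace $K$ by a finite extension and ignore finitely many primes. As in \cite[\S9.1]{SSTT}, the Kuga--Satake construction gives a Hodge-generic point of $M(K)$. It has real multiplication by $E$, so by \S\ref{sec_RM} we may assume that it extends to $\cY\in\cM(\cO_K)$.

Fix a primitive polarization of $X$. At all but finitely many primes, the special endomorphisms for its primitive lattice are the primitive classes in $\Pic(X_{\overline\fP})$, compatibly with $\ell$-adic realizations \cite[Theorem 5.17]{MP1}. We pass to $L$ by the functoriality of special quasi-endomorphisms under embeddings of lattices \cite[\S6]{HM}. This identifies $L_\fP\otimes\Z_{(p)}$ with the orthogonal complement of $\Pic(X_{\overline K})$ in $\Pic(X_{\overline\fP})\otimes\Z_{(p)}$.

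If $v\in L_\fP$, the realization of $cv$ lies in $T\otimes\Z_\ell$ for every $\ell\neq p$. So $cv$ is the class of a line bundle, and its self-intersection is $-2c^2Q(v)$. Parts (1) and (2) now follow from Corollary \ref{single} and Theorem \ref{count}.
\end{proof}

\medskip
\noindent\textbf{Correction to Lemma \ref{superspecial}.} Its first bound should read $\Sigma(S)\leq\log T+\log\log 3T+O(1)$. This is what the proof shows, and only its consequence \eqref{mertens} is used.

\end{document}
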